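# Skein modules away from roots of unity: finite generation, nonvanishing, and a counterexample to the Gunningham–Safronov conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kauffman bracket skein module of every closed oriented 3-manifold becomes finitely generated once the cyclotomic polynomials are inverted in $\mathbb Z[A^{\pm1}]$. The proof uses normal surfaces and bounds the denominators linearly. From this bound we deduce that the skein module over $\mathbb Q(A)$ is never zero, as conjectured by Detcherry, Kalfagianni and Sikora. Finally, we disprove the conjecture that its dimension equals the rank of the degree zero Abouzaid–Manolescu Floer homology.

## 1. Introduction

All 3-manifolds are compact, connected and oriented. Let $R=\mathbb Z[A^{\pm1}]$, and let $S(M)$ be the Kauffman bracket skein module of $M$ over $R$. For an $R$-algebra $k$ put $S(M;k)=S(M)\otimes_Rk$. Write $S_\zeta(M)$ for the specialization at $A=\zeta\in\mathbb C^*$, and put
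$$d(M)=\dim_{\mathbb Q(A)}S(M;\mathbb Q(A)).$$

### Previous results

*Finiteness.* Witten conjectured that $d(M)<\infty$ for closed $M$. Gunningham, Jordan and Safronov [GJS] proved finiteness for the completed skein module. Belletti–Detcherry [BD] and Jordan–Romaidis [JR] proved it over $\mathbb Q(A)$. Belletti [B] recently gave an explicit upper bound, which also bounds $\dim S_\zeta(M)$ when $\zeta$ is not a root of unity. That bound does not provide a common finite generating set. Nor does it show that the dimension is independent of $\zeta$, as expected in [J, Remark 1.2].

*Nonvanishing.* Detcherry, Kalfagianni and Sikora conjectured that $d(M)\ge1$ for all $M$ [DKS, Conjecture 1.6]. Among closed manifolds, they proved it for rational homology spheres. It is also known for explicitly computed families, such as products of a surface and a circle [GM].

*The value of $d(M)$.* Gunningham and Safronov [GS, Conjecture C], following [GJS, §6.3], conjectured that for closed $M$
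$$d(M)=\operatorname{rank}HP^0_\#(M),\tag{1}$$
where $HP^\bullet_\#$ is the framed $SL_2(\mathbb C)$ Floer homology of Abouzaid and Manolescu [AM]. The main theorem of [DKS] shows that $d(M)$ is the number of $SL_2(\mathbb C)$-characters when the character scheme is reduced and the skein module is "tame". This verifies (1) for infinite families. Kitaeff [K] has further results for generic Dehn fillings.

### New results

Let $\Lambda=R[(1-A^k)^{-1}:k\ge1]$.

**Theorem A.** *For every closed $M$, the $\Lambda$-module $S(M;\Lambda)$ is finitely generated.*

So one finite set of links spans the skein module over every field, of any characteristic, in which $A$ is not a root of unity. Since $\Lambda\otimes\mathbb Q$ is a principal ideal domain, it also follows that $\dim S_\zeta(M)=d(M)$ for all but finitely many $\zeta$ that are not roots of unity. Every cyclotomic polynomial has to be inverted, because $S(S^1\times S^2)=R\oplus\bigoplus_{k\ge1}R/(1-A^{2k+4})$ [HP].

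**Theorem B.** *For every compact oriented 3-manifold, $S(M;\mathbb Q(A))\neq0$. If $M$ is closed, there is a finite set of links in $M$ such that, at every sufficiently large level, one of them has nonzero Witten–Reshetikhin–Turaev invariant.*

**Theorem C.** *Let $M$ be $4$-surgery on the figure-eight knot. Its $SL_2(\mathbb C)$-character scheme consists of five reduced points, and*
$$\operatorname{rank}HP^0_\#(M)\le5,\qquad d(M)\ge7.$$
*Hence conjecture (1) is false.*

Theorem C also shows that tameness cannot be dropped from [DKS, Theorem 1.1]. We do not settle [DKS, Conjecture 10.3], which predicts finite generation over $\mathbb Q[A^{\pm1}]$ for irreducible non-Haken manifolds.

Theorem A is proved in §2, without using earlier finiteness theorems. Theorem B is deduced in §3. Sections 4 and 5 prove Theorem C.

Several ideas have earlier sources. The compactness argument with a Euclidean norm is modelled on Bieri–Strebel [BiS]. Our normal surface relation generalizes the relation obtained by sweeping a strand across a sphere [HP]. Detecting skeins by quantum invariants is due to Gilmer–Masbaum [GM], and the Haar integral in §3 is the classical limit of the Yang–Mills measure of [BFK]. The module $\widehat N$ in §4 is the nonsymmetric skein module of Berest–Samuelson [BeS]. The lattice argument there adapts Moser's reduction of singular differential systems.

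## 2. Reducing large links

### 2.1. Degrees and moves

Let $M$ be closed. Fix a simplicial triangulation with edge set $\mathcal E$, and thicken it to a handle decomposition. A vertex $v$ gives a ball $B_v$, an edge $e$ gives a cylinder $C_e=D^2\times[0,1]$, a face gives a plate, and a tetrahedron gives a truncated tetrahedron.

We take the plates so thick that consecutive plates around an edge touch. A truncated tetrahedron then meets the cylinder of each of its edges in one line $\{\theta\}\times[0,1]$, with $\theta\in\partial D^2$. We call this line a *dock*.

Orient $\partial B_v$ as the boundary of $B_v$. It is divided into three kinds of region:

- *islands*, the ends of the cylinders;
- *bridges*, where the plates are attached;
- *lakes*, the small faces of the truncated tetrahedra.

A lake is a triangle. Its corners are ends of docks, and each of its sides borders a bridge.

A framed link has *degree* $n\in\mathbb N^{\mathcal E}$ if it lies in the balls and cylinders and meets each $C_e$ in $n_e$ strands of the form $\{z\}\times[0,1]$. Every link is isotopic to one of this kind. Let $G_n\subset S(M)$ be the span of the links of degree $n$, and put $G_n=0$ if some $n_e<0$. Each $G_n$ is finitely generated, since a tangle in a ball is a combination of crossingless matchings.

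To *insert* a motion of the endpoints $L\cap\partial B_v$ means to shrink the tangle $L\cap B_v$ and fill the resulting collar with the braid traced by the motion. We use three moves.

**(M0)** The strands in a cylinder can be moved by any motion of their positions in $D^2$. This is an isotopy, and it inserts that motion at both ends.

**(M1)** A strand along one edge of a face can be pushed across the plate, so that it runs along the other two edges.

**(M2)** Suppose two strands lie along opposite docks of a tetrahedron. Viewed along their common perpendicular, they are the diagonals of a square. Resolving the crossing writes the link as a combination of two links, with coefficients of the form $\pm A^j$. In each, the two strands are replaced by strands along one of the other two pairs of opposite docks. At each of the four vertices, this inserts the motion of one endpoint along a side of the lake.

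Write $|n|$ for the Euclidean norm.

**Proposition 2.1.** *There is a constant $C$ such that every link $L$ of degree $n$ with $|n|>C$ satisfies*
$$(1-A^k)L\in\sum_{|n'|<|n|}G_{n'}\qquad\text{for some }1\le k\le C|n|.$$

Induction on the integer $|n|^2$ gives the following statement, which implies Theorem A.

**Corollary 2.2.** *Let $G=\sum_{|n|\le C}G_n$, a finitely generated $R$-module. Every link of degree $n$ is carried into $G$ by a product of factors $1-A^k$ with $1\le k\le C|n|$.*

We prove the proposition one direction at a time.

**Lemma 2.3.** *For every unit vector $w\in\mathbb R_{\ge0}^{\mathcal E}$ there is a constant $c$ with the following property. Suppose that $n_e\ge c$ whenever $w_e>0$, and put*
$$J=\sum_{\delta\in\mathbb Z^{\mathcal E},\ |\delta|\le c,\ w\cdot\delta<0}G_{n+\delta}.$$
*Then every link $L$ of degree $n$ satisfies $(1-A^k)L\in J$ for some $1\le k\le c|n|$.*

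*Proof of Proposition 2.1.* For a given $w$, only finitely many $\delta$ occur in the lemma. Choose $\eta>0$ and a neighbourhood $U$ of $w$ such that each $w'\in U$ satisfies $w'\cdot\delta\le-\eta$ for all these $\delta$, and $w'_e\ge\eta$ whenever $w_e>0$. If $n/|n|\in U$ and $|n|$ is large, the lemma applies, and
$$|n+\delta|^2\le|n|^2-2\eta|n|+c^2<|n|^2.$$
Finitely many such neighbourhoods cover the nonnegative unit vectors. ∎

The rest of this section proves Lemma 2.3. "Bounded" and $O(1)$ mean bounded independently of $n$ and $L$. The constant $c$ is chosen large compared with these bounds. We write $\equiv$ for congruence modulo $J$.

### 2.2. Reduction to normal surfaces

Suppose that $w_{xy}>w_{xz}+w_{zy}$ for some face $xyz$. Then (M1) gives $L\in J$. So we may assume all triangle inequalities.

Suppose next that some tetrahedron $0123$ satisfies
$$w_{01}+w_{23}>\max(w_{02}+w_{13},\ w_{03}+w_{12}).$$
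Then $w_{23}>0$, since $w_{01}\le w_{02}+w_{23}+w_{13}$. Likewise $w_{01}>0$. Applying (M2) to strands along $01$ and $23$ gives $L\in J$.

We may therefore assume that each tetrahedron can be labelled so that
$$w_{01}+w_{23}\le w_{02}+w_{13}=w_{03}+w_{12}.\tag{2}$$
Give the normal quadrilateral separating $01$ from $23$ the weight $\frac12(w_{02}+w_{13}-w_{01}-w_{23})$. Give the normal triangles at $0,1,2,3$ the weights
$$\tfrac12(w_{01}+w_{02}-w_{12}),\quad\tfrac12(w_{01}+w_{12}-w_{02}),\quad\tfrac12(w_{23}+w_{02}-w_{03}),\quad\tfrac12(w_{23}+w_{03}-w_{02}).$$
These weights are nonnegative, and the discs meeting an edge $e$ have total weight $w_e$. So they solve the normal surface matching equations.

These equations are homogeneous and rational. Hence they have a nonnegative integer solution with the same support. Fix such a solution, let $F$ be its normal surface, and put $u_e=|F\cap e|$. Since the supports agree, we have:

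- **(F1)** $u_e>0$ if and only if $w_e>0$.
- **(F2)** If an arc of $F$ cuts off $v$ in a face $vxy$, then $w_{xy}<w_{vx}+w_{vy}$.
- **(F3)** If $F$ has a quadrilateral in a tetrahedron, the inequality in (2) is strict.

Give each bridge in $\partial B_v$ a *multiplicity*: the number of arcs of $F$ cutting off $v$ in the corresponding face. The multiplicity of a lake is the number of triangles of $F$ cutting off $v$ in the corresponding tetrahedron.

Let $P_v\subset\partial B_v$ be the union of the bridges and lakes of positive multiplicity and the islands with $u_e>0$. If $P_v$ contains a lake, it contains the adjacent bridges. If it contains a bridge, it contains the adjacent islands. So $P_v$ is a subsurface. By (F1), each of its islands contains at least $c\ge3$ endpoints.

### 2.3. Caps and braids

Let $\alpha\subset\partial B_v$ be an embedded arc that meets $L$ exactly in its two ends. We say that $L$ has a *cap along $\alpha$* if $\alpha$ and an arc of $L\cap B_v$ bound a disc in $B_v$ that misses the rest of $L$.

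**Lemma 2.4.** *If a link of degree $n$ has a cap along an arc $\alpha\subset P_v$, then it lies in $J$.*

*Proof.* Isotope $\alpha$ off the lakes, so that it consists of arcs in islands joined by crossings of bridges. We induct on the number $\ell$ of these crossings.

If $\ell=0$, pull the cap through the cylinder. This lowers some $n_e$ by two, and $w_e>0$ by (F1).

If $\ell=1$, use (M0) to move the two ends along $\alpha$ up to the bridge. An arc of the link now runs along two sides $vx,vy$ of a plate. Push it across to the side $xy$. By (F2), the result lies in $J$.

If $\ell\ge2$, the arc passes through some island between two bridge crossings. Choose an endpoint $p$ in this island other than the ends $a,b$ of $\alpha$. The initial and final pieces of $\alpha$ do not separate the island. So there is an arc $\gamma$ in the island from $p$ to a point of $\alpha$ lying between two bridge crossings, whose interior misses $\alpha$ and the link.

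A neighbourhood of the tripod $\alpha\cup\gamma$ is a disc containing only the endpoints $a,p,b$. Under this disc, the cap and the strand ending at $p$ have a diagram with one crossing. Its two resolutions have caps along the arcs from $a$ to $p$ and from $p$ to $b$ in the tripod. Both arcs cross fewer than $\ell$ bridges, and both links have degree $n$. ∎

If $P_v=\partial B_v$ for some $v$, expand $L\cap B_v$ in crossingless matchings. Each has a cap, so $L\in J$ and we are done.

We may thus assume that each $\partial B_v$ has a lake outside $P_v$. Remove a point of that lake and identify the rest of the sphere with the oriented plane. Frame inserted braids by a constant direction in this plane. Write $\operatorname{wr}(\beta)$ for the exponent sum of a planar braid $\beta$.

We use the following standard fact about surface braid groups.

**(∗)** *For a connected oriented surface $P$ and $m\ge2$, consider the map from the $m$-strand braid group of $P$ to $H_1(P;\mathbb Z)$ that adds up the trajectories. Its kernel is generated by half twists along arcs.*

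Indeed, the symmetric power $\operatorname{Sym}^mP$ has fundamental group $H_1(P)$. The configuration space is the complement of its diagonal, and the meridians of the diagonal are the half twists.

**Lemma 2.5.** *Let $L$ have degree $n$. Let $L_\beta$ be obtained by inserting a braid $\beta$ in $P_v$ whose trajectories add up to zero in $H_1(P_v)$. Then*
$$L_\beta\equiv A^{\varepsilon\operatorname{wr}(\beta)}L,$$
*where $\varepsilon=\pm1$ depends only on orientation conventions and is the same for all $v$.*

*Proof.* Let $\sigma$ be a half twist along $\alpha\subset P_v$. The skein relation gives $L_{\sigma^{\pm1}}=A^{\pm\varepsilon}L+A^{\mp\varepsilon}L'$, where $L'$ has a cap along $\alpha$. By Lemma 2.4, $L'\equiv0$. Now apply (∗) to each component of $P_v$. ∎

### 2.4. The relation carried by a normal surface

We apply (M2) once for each quadrilateral of $F$, and show that the result is a multiple of $L$ modulo $J$.

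A quadrilateral separating $01$ from $23$ meets two pairs of opposite edges, $\{02,13\}$ and $\{03,12\}$. We will call one pair its *inputs* and the other its *outputs*. When (M2) takes strands from one pair to the other, the endpoint at vertex $0$ travels beside the bridge of the face $023$. This is the face in which the quadrilateral cuts off $0$. The same description holds at the other vertices.

The Klein four-group of rotations of the tetrahedron preserves the quadrilateral and each pair of opposite edges, and it is transitive on vertices. We can therefore choose the inputs so that *at all four vertices the endpoint travels with the bridge on its left*.

For every quadrilateral of $F$, use (M0) to place a separate strand of $L$ at each of its two input docks. This is possible by (F1). Call these boundedly many strands *mobile*, and give them fixed framings by pushing any twisting into the balls. Keep all other strands stationary near the axes of the cylinders. Strands at the same dock are understood to be slightly displaced from one another.

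Now apply (M2) for each quadrilateral in turn. By (F3), the term with strands along $01$ and $23$ lies in $J$. By (2), the term with strands at the outputs has the same value of $w\cdot(\text{degree})$ as before. Thus $L$ is congruent to a unit times a link whose mobile strands are all at the output docks.

Next we return the mobile strands to the input docks. Fix an edge $e=xy$. For $\theta\in\partial D^2$, let $a_x(\theta)$ and $a_y(\theta)$ be the multiplicities of the bridges attached at angle $\theta$ to the two ends of $C_e$. In a face containing $e$, each point of $F\cap e$ lies on one arc, and that arc cuts off either $x$ or $y$. Hence
$$a_x(\theta)+a_y(\theta)=u_e.$$
Give the two islands of $e$ the multiplicities
$$m_{e,x}=\min a_x,\qquad m_{e,y}=u_e-m_{e,x}.\tag{3}$$
The multiplicities of all islands, bridges and lakes now define a 2-chain $b_v$ on $\partial B_v$, supported in $P_v$. We compute its boundary.

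Along a side of a lake, the multiplicity of the bridge exceeds that of the lake by the number of quadrilaterals that send an endpoint along this side. By our choice of inputs, this part of $\partial b_v$ is exactly the sum of the trajectories inserted by (M2).

Along the boundary circles of the two islands of $e$, the chains $\partial b_x$ and $\partial b_y$ have coefficients $m_{e,x}-a_x$ and $m_{e,y}-a_y$. These are negatives of each other. The two islands also induce opposite orientations on $\partial D^2$. So both give *the same* 1-chain $\rho_e$ on $\partial D^2$.

Since $\partial b_x$ is a cycle, $\partial\rho_e$ is the sum of the input docks on $e$ minus the sum of the output docks, counted with multiplicity. If no quadrilateral meets $e$, then $a_x$ is constant and $\rho_e=0$. We can therefore use (M0) to move the mobile strands around each cylinder from the outputs to the original input positions, along paths that add up to $\rho_e$.

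Let $L^*$ be the resulting link. Up to boundedly many framing twists, it is obtained from $L$ by inserting at each $v$ a braid $\beta_v$ in $P_v$ whose trajectories add up to $\partial b_v$. We have $L\equiv\pm A^{O(1)}L^*$, so Lemma 2.5 gives
$$L\equiv\pm A^{\varepsilon\sum_v\operatorname{wr}(\beta_v)+O(1)}L.\tag{4}$$

The exponent sum of a planar braid with trajectories $z_i$ is $\frac1\pi\sum_{i<j}\Delta\arg(z_i-z_j)$. Pairs of mobile points contribute a bounded amount, because their motion was chosen independently of $L$ and $n$. Each stationary point contributes twice the winding number of $\partial b_v$ around it. This winding number is the multiplicity of its island. By (3),
$$\sum_v\operatorname{wr}(\beta_v)=2\sum_{e=xy}(m_{e,x}+m_{e,y})\,n_e+O(1)=2\,u\cdot n+O(1).$$

So (4) says that $(1\mp A^j)L\in J$ for some $j=2\,u\cdot n+O(1)$. Hence $(1-A^{2j})L\in J$. By (F1) we have $u\cdot n\ge c$, so $1\le2j\le c|n|$ when $c$ is large. This proves Lemma 2.3, and with it Theorem A. ∎

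## 3. Nonvanishing

Let $M$ be closed, and put $\zeta_r=-e^{\pi i/2r}$, a primitive $4r$-th root of unity. The Witten–Reshetikhin–Turaev invariant is a linear map $Z_r:S_{\zeta_r}(M)\to\mathbb C$. Its normalization will not matter.

Choose a Heegaard splitting $M=H_1\cup_\Sigma\overline{H_2}$ of genus $g\ge2$, with framed trivalent spines $\Gamma_i\subset H_i$. We use the following standard properties of the $SU(2)$ TQFT at $\zeta_r$; see [BHMV], and [MP] for this choice of root.

1. There is a finite-dimensional Hilbert space $V_r$ attached to $\Sigma$, and a skein $z$ in either handlebody defines a vector $[z]\in V_r$. For links $L_i\subset H_i$, the product $\langle[L_1],[L_2]\rangle$ is a nonzero constant times $Z_r(L_1\cup L_2)$.
2. A simple closed curve $\gamma\subset\Sigma$ defines a self-adjoint operator with $T_\gamma[z]=[\gamma\cdot z]$.
3. For each $i$, the $r$-admissible colourings of $\Gamma_i$ form an orthogonal basis of $V_r$. The colours lie in $\{0,\dots,r-2\}$. The meridian of an edge of colour $j$ acts by $-2\cos(\pi(j+1)/r)$.

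Let $D_i=\sum_\gamma(2+T_\gamma)$, summed over the $3g-3$ meridians of $\Gamma_i$. Put $D=D_1+D_2$ and $h=4(6g-6)$. Then $D_i\ge0$ and $0\le D\le h$.

**Lemma 3.1.** *The least eigenvalue of $D$ tends to $0$ as $r\to\infty$.*

*Proof.* Fix $k$ and consider the skein
$$\Big(\sum_\gamma(2-\gamma)\Big)^k\cdot\emptyset\in S(H_1),$$
where the sum runs over all $6g-6$ meridians. Expand it in colourings of $\Gamma_1$. Only quantum integers appear as denominators, so the coefficients are regular at $A=-1$. Let $a_k(A)$ be the coefficient of the zero colouring. Let $v=[\emptyset]$ be the vector of the empty link in $H_1$. For large $r$, orthogonality gives
$$\langle(h-D)^kv,v\rangle=a_k(\zeta_r)\,\|v\|^2.$$
Since $\zeta_r\to-1$, it follows that $\liminf_r\|h-D\|^k\ge a_k(-1)$.

At $A=-1$, a link with components $K_j$ defines the function $\prod_j(-\operatorname{tr}\rho(K_j))$ on $\operatorname{Hom}(\pi_1H_1,SU(2))=SU(2)^g$. A nonzero colouring of $\Gamma_1$ defines a spin network function, whose Haar integral vanishes by Schur orthogonality. Therefore
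$$a_k(-1)=\int_{SU(2)^g}\Big(\sum_\gamma\big(2+\operatorname{tr}\rho(\gamma)\big)\Big)^k\,d\rho.$$
The sum is a continuous nonnegative function, and it attains its maximum $h$ at the trivial representation. So $a_k(-1)^{1/k}\to h$ as $k\to\infty$. Hence $\|h-D\|\to h$, which proves the lemma. ∎

*Proof of Theorem B.* Fix $0<\epsilon<1$ and put $\kappa=2-2\cos\pi\epsilon>0$. Let $U_i\subset V_r$ be spanned by the colourings of $\Gamma_i$ whose colours are all at most $\epsilon r$. Let $\Pi_i$ be the orthogonal projection onto $U_i$. By property 3,
$$D_i\ge\kappa(1-\Pi_i).$$
If $U_1\perp U_2$, then $\Pi_1+\Pi_2\le1$, and so $D\ge\kappa$. By Lemma 3.1, this is impossible for large $r$.

Thus, for all large $r$, two such colourings pair nontrivially. Expand their Jones–Wenzl idempotents. We obtain a link $L_r$ with $Z_r(L_r)\ne0$ that lies near $\Gamma_1\sqcup\Gamma_2$ and has at most $\epsilon r$ strands along each edge.

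Isotope the graph $\Gamma_1\sqcup\Gamma_2$, once and for all, into the balls and cylinders of §2. Arrange that its vertices lie in the balls and its edges run straight through the cylinders. Then $L_r$ is isotopic to a link of some degree $n$ with $|n|\le C'\epsilon r$, where $C'$ is independent of $\epsilon$ and $r$.

Choose $\epsilon$ so that $CC'\epsilon<4$. By Corollary 2.2, $L_r$ is carried into $G$ by a product of factors $1-A^k$ with $1\le k<4r$. None of them vanishes at $\zeta_r$. Hence $Z_r$ is nonzero on $G$ for every large $r$. As $G$ is spanned by finitely many links, this proves the second assertion of the theorem.

If $S(M;\mathbb Q(A))$ were zero, one nonzero Laurent polynomial would annihilate $G$. It would then vanish at $\zeta_r$ for all large $r$, which is impossible.

Finally, if $M$ has boundary, fill it with handlebodies to obtain a closed manifold $M'$. Every link in $M'$ can be pushed off these handlebodies, so $S(M;\mathbb Q(A))$ surjects onto $S(M';\mathbb Q(A))\neq0$. ∎

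## 4. A lower bound for Dehn fillings

In this section all skein modules are over $K=\mathbb C(A)$, which does not change $d(M)$. Let $E$ be a knot exterior with boundary torus $T$, meridian $m$ and longitude $l$. Write $E(p)$ for the filling along $pm+l$. The module $N=S(E;K)$ is a left module over the skein algebra $\mathcal B$ of $T$.

**Proposition 4.1.** *Suppose that $N$ is free of finite rank $\nu$ over $K[m]$. Then there is a constant $c$ such that*
$$d(E(p))\ge\tfrac12\nu p+c$$
*for every even integer $p$, with equality for all sufficiently large even $p$.*

The inequality has no exceptional slopes. We will apply it at a boundary slope.

### 4.1. A formula for the filled module

Let $V$ be the solid torus used to fill $E$ along a slope $\alpha$.

**Lemma 4.2.** $S(E\cup V;K)\cong S(V;K)\otimes_{\mathcal B}N$.

*Proof.* Write $S(V;K)=\mathcal B/I$ for a right ideal $I$. We must show that the kernel of the surjection $N\to S(E\cup V;K)$ lies in $IN$.

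Let $P$ be the skein module of a collar $T\times[0,1]\subset V$, relative to two framed points on the side facing $E$. Let $P_V$ be the corresponding relative skein module of $V$, and put
$$Q=\ker(P/IP\to P_V).$$
The kernel of $N\to S(E\cup V;K)$ is spanned by differences of links related by passing one strand through the core of $V$. Each difference is obtained by gluing a tangle in $E$ to an element of $\ker(P\to P_V)$. So it suffices to show that $Q=0$.

The two-strand braid group of $T$ acts on $Q$, with braids framed by a constant direction of the flat torus. Joining the two points by an arc gives a map $P/IP\to\mathcal B/I$. This map factors through $P_V$, so it kills $Q$. By the skein relation, every half twist therefore acts on $Q$ as the scalar $A^{\pm1}$.

Let $X_i$ and $Y_i$ be the braids that move the $i$-th point once along a straight curve in the directions $m$ and $l$, the two points being in general position. The product $X_1X_2$ is central, since it comes from a loop of translations of $T$. By (∗), $X_2$ acts on $Q$ as a nonzero scalar times $X_1$. So $X_1^2$ commutes with $Y_1$ on $Q$.

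On the other hand, the commutator of $X_1$ and $Y_1$ takes the first point once around the second. It is a full twist, so it acts on $Q$ as $A^{\pm2}$. Thus $A^4=1$ on $Q$, and $Q=0$. ∎

Let $\mathcal T$ be the quantum torus over $K$, with basis $e_a$ for $a\in H_1(T;\mathbb Z)$ and product $e_ae_b=A^{a\cdot b}e_{a+b}$, where $a\cdot b$ is the intersection number. Let $\theta(e_a)=e_{-a}$. By Frohman and Gelca [FG], $\mathcal B\cong\mathcal T^\theta$, and a simple closed curve of class $\pm a\neq0$ corresponds to $e_a+e_{-a}$.

**Lemma 4.3.** *As right $\mathcal B$-modules, $S(V;K)\cong\mathcal T/\big((1+e_\alpha)\mathcal T+\mathcal T^\theta\big)$.*

*Proof.* Let $\beta$ be a curve meeting $\alpha$ once. The quotient $\mathcal T/(1+e_\alpha)\mathcal T$ has basis $v_j=e_{j\beta}$ for $j\in\mathbb Z$, and $\theta$ acts on it by $v_j\mapsto v_{-j}$. So the module in the statement has basis $v_1,v_2,\dots$, with $v_0=0$ and
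$$v_j\cdot\alpha=-(A^{2j}+A^{-2j})v_j,\qquad v_j\cdot\beta=v_{j+1}+v_{j-1}.$$
These are also the formulas for the basis of $S(V;K)$ given by the core with colour $j-1$. The curves $\alpha$ and $\beta$ generate $\mathcal B$ over $K$. ∎

Put $\widehat N=\mathcal T\otimes_{\mathcal B}N$ and $s=\theta\otimes1$. Then $s$ is an involution with fixed space $N$, and $se_as=e_{-a}$. The two lemmas give
$$S(E(p);K)\cong\widehat N\big/\big((1+e_{pm+l})\widehat N+N\big).\tag{5}$$

### 4.2. Proof of Proposition 4.1

Write $\mu=e_m$, so that the meridian acts as $\mu+\mu^{-1}$. Let $W=\ker(1+s)$, so that $\widehat N=N\oplus W$.

**Step 1: $\widehat N$ is free of rank $\nu$ over $K[\mu^{\pm1}]$.** Its torsion submodule is stable under $s$ and $\mathcal T$. The $s$-invariant part of this submodule is $K[m]$-torsion in $N$, and so is zero. Hence $s=-1$ on the torsion submodule, which forces $\mu^2=1$ there. Conjugating by $e_l$ gives $A^4=1$ there. So $\widehat N$ is torsion-free.

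Multiplication by $\mu-\mu^{-1}$ now embeds each of the $K[m]$-modules $N$ and $W$ in the other. Thus $\widehat N$ is finitely generated of rank $2\nu$ over $K[m]$, and the claim follows. Fix a $K[\mu^{\pm1}]$-basis of $\widehat N$.

**Step 2: the filled module is a cokernel.** The operator $s_p=e_{pm+l}\,s$ is an involution. Put $W_p=\ker(1+s_p)=(1-s_p)\widehat N$. Since
$$(1+e_{pm+l})s=(1+s)-(1-s_p),$$
the right side of (5) is $\widehat N/(W_p+N)$. This is the cokernel of
$$\partial_p=1-s:\ W_p\longrightarrow W.$$
On $W_p$ we have $\partial_p=1+\psi$, where $\psi=e_{pm+l}^{-1}$. Also $\psi\mu=q\mu\psi$, with $q=A^{\pm2}$.

**Step 3: dimensions of truncations.** Let $N_\infty=K((\mu^{-1}))\otimes_{K[\mu^{\pm1}]}\widehat N$. A *lattice* is the $K[[\mu^{-1}]]$-span of a basis of $N_\infty$. The map $\psi$ extends to $N_\infty$ and takes lattices to lattices. Let $\mathcal L_0$ be the lattice of our fixed basis, and put
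$$\operatorname{vol}\mathcal L=\dim_K\mathcal L/(\mathcal L\cap\mathcal L_0)-\dim_K\mathcal L_0/(\mathcal L\cap\mathcal L_0).$$
Then $\operatorname{vol}(\mu\mathcal L)=\operatorname{vol}\mathcal L+\nu$.

Let $t$ be $s$ or $s_p$. It conjugates $\mu$ to a scalar multiple of $\mu^{-1}$, so it reverses the exponents of $\mu$ up to a bounded error. If $z=-tz$ lies in a given lattice, its exponents are therefore bounded both above and below. So $\ker(1+t)\cap\mathcal L$ is finite-dimensional.

Moreover, for every sufficiently large lattice $\mathcal L$,
$$\ker(1+t)\longrightarrow N_\infty/\mathcal L\quad\text{is surjective}.\tag{6}$$
Indeed, each class has a representative $z\in\widehat N$ with nonnegative exponents. Then $tz\in\mathcal L$, so $z-tz$ represents the same class.

It follows that there are constants $b$ and $b_p$ such that, for all sufficiently large $\mathcal L$,
$$\dim(W\cap\mathcal L)=\operatorname{vol}\mathcal L+b,\qquad\dim(W_p\cap\mathcal L)=\operatorname{vol}\mathcal L+b_p.\tag{7}$$
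The identity $e_me_ae_m=e_{a+2m}$ gives $s_{p+2}=\mu s_p\mu^{-1}$. Hence $W_{p+2}=\mu W_p$ and $b_{p+2}=b_p-\nu$. Setting $c=b-b_0$, we get
$$b-b_p=\tfrac12\nu p+c\qquad(p\text{ even}).\tag{8}$$

**Step 4: truncating $\partial_p$.** Choose lattices with $\mathcal L'+\psi\mathcal L'\subset\mathcal L$ for which $\iota_p=\dim_K\mathcal L/\mathcal L'$ is as small as possible. The inclusion and $\psi$ induce linear maps
$$f,g:\mathcal L'/\mu^{-1}\mathcal L'\longrightarrow\mathcal L/\mu^{-1}\mathcal L$$
between spaces of dimension $\nu$.

We claim that the polynomial $\det(f+xg)$ is not identically zero. Otherwise, by Kronecker's normal form for singular pencils, there is a subspace $Y$ with $\dim(fY+gY)<\dim Y$. The preimages of $Y$ in $\mathcal L'$ and of $fY+gY$ in $\mathcal L$ would then be an allowed pair of lattices with smaller $\iota_p$.

The map induced by $1+\psi$ from $\mu^j\mathcal L'/\mu^{j-1}\mathcal L'$ to $\mu^j\mathcal L/\mu^{j-1}\mathcal L$ is $f+q^jg$. Since $q$ is not a root of unity, it is invertible for all large $j$. Hence, for large $j$, the map
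$$1+\psi:N_\infty/\mu^j\mathcal L'\longrightarrow N_\infty/\mu^j\mathcal L$$
is bijective. By (6) and the snake lemma, $\partial_p$ has the same kernel and cokernel as its restriction
$$W_p\cap\mu^j\mathcal L'\longrightarrow W\cap\mu^j\mathcal L.$$
Now (7) and (8) give
$$d(E(p))=\tfrac12\nu p+c+\iota_p+\dim\ker\partial_p.$$
This proves the inequality.

Finally, $\psi$ is a scalar multiple of $\mu^{-p}e_l^{-1}$. So $\psi\mathcal L_0\subset\mu^{-1}\mathcal L_0$ for large $p$. Then $\iota_p=0$ and $1+\psi$ is injective, and equality holds. ∎

## 5. Proof of Theorem C

Let $E$ be the exterior of the figure-eight knot, and let $M=E(4)$.

### The skein module

We use two published results.

- The skein module of $E$ is free of rank $3$ over $K[m]$ [L, Theorem 2].
- For all but finitely many even integers $p$,
$$d(E(p))=\tfrac12\big(|4+p|+|4-p|\big)+1+\tfrac12|p|.$$
This is a special case of [DKS, Theorem 6.3].

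So $d(E(p))=\frac32p+1$ for large even $p$. Proposition 4.1 therefore holds with $\nu=3$ and $c=1$. Taking $p=4$ gives
$$d(M)\ge7.$$

### The representations

We show that $\pi_1M$ has exactly five conjugacy classes of representations in $SL_2(\mathbb C)$, and that each satisfies $H^1(M;\operatorname{Ad}\rho)=0$.

*Reducible representations.* Since $H_1(M)=\mathbb Z/4$, there are three classes of diagonal representations. The meridian has eigenvalue $x=1$, $x=-1$ or $x=\pm i$. The adjoint representation is $\mathbb C\oplus\mathbb C_{x^2}\oplus\mathbb C_{x^{-2}}$, and $x^2=\pm1$.

We have $H^1(M;\mathbb C)=0$. The group $H^1(M;\mathbb C_{-1})$ embeds in $H^1(E;\mathbb C_{-1})$, which vanishes because the Alexander polynomial $t^2-3t+1$ is nonzero at $-1$. So $H^1(M;\operatorname{Ad}\rho)=0$ in all three cases. The same vanishing shows that every reducible representation is diagonalizable.

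*Irreducible representations.* We use the standard description recalled in [DKS, §6.1]. The character scheme of $E$ is reduced. Every irreducible representation of $\pi_1E$ is conjugate to one that sends the two meridional generators to
$$\begin{pmatrix}x&1\\0&x^{-1}\end{pmatrix},\qquad\begin{pmatrix}x&0\\\tau&x^{-1}\end{pmatrix},\qquad\text{where}\quad\tau^2+(3-x^2-x^{-2})(1-\tau)=0.$$
The pair $(x,\tau)$ is unique up to $x\mapsto x^{-1}$. The eigenvalue $y$ of the longitude on the first basis vector satisfies the $A$-polynomial equation
$$y+y^{-1}=x^4-x^2-2-x^{-2}+x^{-4}.\tag{9}$$
Equivalently,
$$(yx^4-1)(yx^{-4}-1)=-y\,(x+x^{-1})^2.\tag{10}$$

A representation of $\pi_1M$ has $yx^4=1$, so (10) forces $x=\pm i$. Take $x=i$. Then $y=1$ and $\tau^2-5\tau+5=0$. This equation has two simple roots, and both give irreducible representations. Near each of them, the character scheme of $E$ is a smooth curve with local coordinate $x$.

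Near these points the meridian has distinct eigenvalues, so the filling relation $\rho(m^4l)=1$ is the single equation $yx^4=1$. Both factors on the left of (10) vanish at the point, and their product vanishes to order exactly two. So $yx^4-1$ has a simple zero. Thus $M$ has exactly two irreducible characters, and both are reduced isolated points. The tangent space at an irreducible character is $H^1(M;\operatorname{Ad}\rho)$, so this group vanishes.

### The Floer homology

By the vanishing of $H^1$, the tangent space of the representation scheme at each point is the tangent space of the orbit. So the scheme is smooth. It is the disjoint union of five orbits: two points, one copy of $SL_2(\mathbb C)/\mathbb C^*$, and two copies of $PSL_2(\mathbb C)$. In particular, the character scheme consists of five reduced points.

The group $HP^\bullet_\#(M)$ is the hypercohomology of a perverse sheaf on the representation scheme. When that scheme is smooth, the sheaf restricts on each component of complex dimension $k$ to a rank one local system placed in degree $-k$ [AM, Theorem 1.4].

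Each orbit therefore contributes to $HP^0_\#(M)$ its $k$-th cohomology with rank one local coefficients. The orbits have $k=0,0,2,3,3$. According to the value of $k$, they are homotopy equivalent to a point, $S^2$ or $\mathbb RP^3$. So each contributes rank at most one, and
$$\operatorname{rank}HP^0_\#(M)\le5<7\le d(M).\qquad∎$$

**Remark.** Equation (9) suggests where the discrepancy comes from. Substituting $y=x^{-p}$ gives an equation of degree $p$ in $x+x^{-1}$ when $p>4$. At $p=4$ the leading terms cancel and the degree is $2$, so two solutions have moved to infinity. The bound of Proposition 4.1 is unaffected by this cancellation. Our example does not rule out a version of (1) for the completed skein module of [GJS].
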